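\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\newcommand{\N}{\mathcal N}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\WF}{WF_a}
\newenvironment{stm}[1]{\par\medskip\noindent{\bf #1}\ \itshape}{\par\medskip}
\newcommand{\sub}[1]{\par\medskip\noindent{\bf #1}\par\smallskip}

\title{Spectral determination of analytic surfaces without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

This paper takes up the inverse problem which lies behind [Z]. There Zelditch,
extending work of Guillemin [G], showed that the singularities of the wave trace
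at a non-degenerate closed geodesic and its iterates determine the quantum
Birkhoff normal form of the Laplacian along that geodesic. Two obstacles separate
such a result from a determination of the metric. The contributions of geodesics
of equal length are superposed, and the spectrum does not say which geodesic a
contribution comes from. Our purpose is to overcome both obstacles on real
analytic surfaces without conjugate points. We show that in almost every conformal
class, {\it every} such metric is determined by its spectrum among surfaces of the
same kind. Nothing is assumed about multiplicities or gaps in the length spectrum.

To state the results, let $\A$ be the class of closed, connected, orientable, real
analytic Riemannian surfaces of genus $h\geq 2$ without conjugate points. It
contains all such analytic surfaces of non-positive curvature. Let $X$ be the
conformal structure of $(M,g)\in\A$. A non-trivial free homotopy class $\gamma$ of
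oriented loops has two lengths: its minimal $g$-length $L_g(\gamma)$, and its
length $\ell_X(\gamma)$ in the hyperbolic metric of $X$. The {\it trace field}
$$K_X=\Q\big(\cosh\tfrac12\ell_X(\gamma):\gamma\neq1\big)$$
has transcendence degree at most $6h-6$. We call $X$ {\it transcendental} if
equality holds. This excludes a countable union of proper real analytic subsets of
Teichm\"uller space, which is a meagre set of measure zero.

\begin{stm}{Theorem I}
Let $(M,g)\in\A$ have transcendental conformal structure. If $(M',g')\in\A$ and
$Spec(M',g')=Spec(M,g)$, then $(M',g')$ is isometric to $(M,g)$.
\end{stm}

The hypothesis involves only the $6h-6$ moduli, and leaves the conformal factor
free. Each negative analytic function on $X$ is the curvature of a unique
conformal metric [KW], which is analytic by elliptic regularity. We therefore
obtain:

\begin{stm}{Corollary I.1}
Almost every closed Riemann surface $X$ of genus at least two has the following
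property. For every negative real analytic function $\kappa$ on $X$, the conformal
metric of curvature $\kappa$ is determined in $\A$, up to isometry, by its
spectrum.
\end{stm}

Some hypothesis on $X$ is necessary, in view of the isospectral surfaces of
Vign\'eras [V] and Sunada [Su]. Our second result needs none.

\begin{stm}{Theorem II}
The surfaces in $\A$ with a given spectrum belong to finitely many conformal
equivalence classes. The trace fields of these classes all have the same
algebraic closure.
\end{stm}

For metrics of constant curvature, finiteness is a theorem of McKean [Mc] and
generic uniqueness is a theorem of Wolpert [W], whose exceptional set is smaller
than ours; see [BLS] for recent variations. In variable negative curvature,
Guillemin and Kazhdan [GK] proved that isospectral deformations are trivial, and
Paternain, Salo and Uhlmann [PSU] extended this to Anosov surfaces. Otal [O] and
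Croke [C] proved global uniqueness from the {\it marked} length spectrum. The
results for unmarked data known to us are local. DeWitt, Durham, Marshall Reber
and O'Hare [DDMO] show that a negatively curved metric with exponentially
separated length spectrum is determined among nearby metrics. Humbert [Hu] proves
local determination of hyperbolic surfaces by the unmarked length spectrum.
Isospectral sets of surfaces are compact by [OPS], and Sarnak [Sa] conjectured
that they are finite. Within $\A$, Theorem I settles this over the transcendental
conformal classes, and Theorem II reduces it to a question about one exceptional
conformal class at a time. We do not settle that remaining question.

Let us describe the main ideas. Write $m(\gamma)$ for the largest $m$ such that
$\gamma$ is an $m$-th power. The starting point is a family of spectral invariants
in which the conformal factor appears only through the range of summation.

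\begin{stm}{Theorem B}
On $\A$, the spectrum determines for each $r>0$ the finite sum
$$W(r)=\sum_{\gamma:\;L_g(\gamma)=r}\ \frac{1}{m(\gamma)}\,
\frac{1}{e^{\ell_X(\gamma)}-1}.\leqno(0.1)$$
\end{stm}

To prove it, we continue the contribution of a closed geodesic to the wave trace
analytically to all later times, instead of expanding it asymptotically as in [Z].
This way of separating the terms of a trace is due to Eskin, Ralston and Trubowitz
[ERT], who used it for analytic potentials on flat tori. From the separated term
one computes the mass of the Brownian loop measure of Lawler and Werner [LW] on
the corresponding homotopy classes. That mass is conformally invariant, and its
value is known from work of Le Jan and of Wang and Xue (see [WX]).

The rest of the paper extracts the metric from the numbers (0.1). Up to a rational
number, each term of (0.1) is a {\it positive} square root of an element of $K_X$.
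Square roots from different quadratic extensions are linearly independent, and
those from the same extension cannot cancel. So each number $W(r)$ splits into
many invariants. This gives Theorem II, and in the transcendental case it isolates
the simple closed curves and determines $X$. It then determines the marking of the
lengths, up to interchanging curves which have equal length in every hyperbolic
metric. Such coincidences are abundant (Horowitz [Hor], Randol [Ra]). We avoid
classifying them by placing a given curve inside a longer one which winds three
times around a fixed simple geodesic, for a long time on each occasion. The curves
equivalent to this longer one can be described explicitly. The quadratic fields
attached to closed geodesics are familiar from the work of Reid [Re] on arithmetic
surfaces.

The paper is organized as follows. In \S1 we collect facts about lengths and
characters. Theorem B is proved in \S2 and Theorem II in \S3. In \S4 we recover a
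transcendental conformal structure, in \S5 we study curves of equal hyperbolic
length, and in \S6 we complete the proof of Theorem I.

\section{Preliminaries}

Isospectral surfaces have the same area and genus, by the first two heat
invariants. We fix a closed oriented surface $S$ of genus $h\geq2$, with
fundamental group $\Gamma$ and Teichm\"uller space $\T$. Free homotopy classes are
identified with conjugacy classes in $\Gamma$. No $\gamma\neq1$ is conjugate to
its inverse.

\sub{\S1.1: Lengths}

A point $X\in\T$ identifies the universal cover with the hyperbolic plane $\Hy$,
and $\Gamma$ with a subgroup of $PSL_2(\R)\subset PGL_2(\R)=Isom(\Hy)$. We write
$u^+,u^-$ for the attracting and repelling fixed points of $u\neq 1$. Two elements
of $\Gamma$ with a common fixed point are powers of one element. Fix $o\in\Hy$.
For a metric $g$ on $S$, lifted to $\Hy$, put $|\gamma|_g=d_g(o,\gamma o)$. For
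the hyperbolic metric we write $|\gamma|_X$.

If $g$ has no conjugate points, all its geodesics in $\Hy$ are minimizing. Hence
every closed geodesic in the class $\gamma$ has length $L_g(\gamma)$, and
$L_g(\gamma^k)=|k|L_g(\gamma)$.

By the Morse lemma, minimizing $g$-segments stay within bounded distance of
hyperbolic ones. Thus, uniformly for $y$ on the hyperbolic segment $[x,z]$,
$$d_g(x,y)+d_g(y,z)=d_g(x,z)+O(1).\leqno(1.1)$$
For $x$ on the axis of $\gamma$ we have
$\lim_k d_g(x,\gamma^kx)/k\leq L_g(\gamma)\leq d_g(x,\gamma x)$. So (1.1) gives
$d_g(x,\gamma x)=L_g(\gamma)+O(1)$, uniformly in $\gamma$ and $x$.

We call a factorization $\gamma=y_1\cdots y_p\neq1$ {\it $C$-tight} if
$\sum|y_i|_X\leq\ell_X(\gamma)+C$.

\begin{stm}{(1.2) Lemma}
Let $g$ have no conjugate points.

(i) For a $C$-tight factorization, $L_g(\gamma)=\sum|y_i|_g+O(1)$, with a bound
depending only on $C,p,g,X,o$.

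(ii) Let $u_i\neq1$ and $s_i$, $i\in\Z/p$, be fixed elements of $\Gamma$ with
$s_iu_{i+1}^+\neq u_i^-$. When all $k_i$ are large, the factorization
$u_1^{k_1}s_1\cdots u_p^{k_p}s_p$ is $C$-tight with $C$ independent of the $k_i$,
and
$$L_g(u_1^{k_1}s_1\cdots u_p^{k_p}s_p)=\sum k_iL_g(u_i)+O(1).$$
\end{stm}

\begin{proof}
(i) Each point $x_i=y_1\cdots y_io$, $0\le i\le p$, is moved by $\gamma$ a
hyperbolic distance at most $\ell_X(\gamma)+C$. Since $\ell_X(\gamma)$ is bounded
below, $x_i$ lies within bounded distance of the axis. The distances between
consecutive projections to the axis then add up to at most $\ell_X(\gamma)+O(1)$.
So the projections occur in order, up to a bounded error, and (1.1) applies.

(ii) After division by $\pm e^{k\ell_X(u)/2}$, the matrix $u^k$ tends to the
projection with image $u^+$ and kernel $u^-$. The hypothesis says that the
limiting product has non-zero trace. This gives the formula for $\ell_X$, and
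hence tightness. Now apply (i) and $|u^k|_g=kL_g(u)+O(1)$.
\end{proof}

\sub{\S1.2: Characters}

Let $V$ be the variety of characters of representations
$\varrho:\Gamma\to SL_2(\C)$. Put
$$t_\gamma(\varrho)=\tr\varrho(\gamma),\qquad D_\gamma=t_\gamma^2-4.$$
Let $R$ be the $\Q$-algebra generated by the $t_\gamma$. The variety $V$ is
irreducible of dimension $6h-6$, it is smooth at irreducible characters, and
$\C[V]=R\otimes\C$ (see [Go], [RBC]). Let $K$ be the fraction field of $R$. Note
that $D_{\gamma^k}/D_\gamma$ is a square in $K$.

Each $X\in\T$ lifts to a real point $x\in V$, with
$|t_\gamma(x)|=2\cosh\frac12\ell_X(\gamma)$. A continuous choice of lifts embeds
$\T$ as an open set of smooth real points, which is Zariski dense. Evaluation at
$x$ maps $R$ onto a ring $R_X\subset\R$ with fraction field $K_X$. Comparing
dimensions, {\it $X$ is transcendental if and only if this evaluation is
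injective}. Since $R$ is countable, the exceptional set is as described in \S0.

Let $\beta$ be a non-separating simple closed curve, represented by the first
member of a standard system of generators $a,b,\dots$ of $\Gamma$. Take a Fuchsian
$\varrho$ with $\varrho(a)$ diagonal. Replacing $\varrho(b)$ by
$\varrho(b)\,\mathrm{diag}(z,z^{-1})$, and keeping the other generators, defines a
representation $\varrho_z$. Its traces are Laurent polynomials in $z$. For $z>0$
it is the Fenchel--Nielsen twist along $\beta$ by $2\log z$, and its lengths
satisfy the standard estimate
$$\ell_z(\gamma)=2\,i(\gamma,\beta)\,|\log z|+O_\gamma(1),\qquad 0<z<\infty,
\leqno(1.3)$$
where $i$ is the geometric intersection number.

\begin{stm}{(1.4) Lemma}
Let $X$ be transcendental and $\ell_X(\gamma)=\ell_X(\delta)>0$. Then
$i(\gamma,\beta)=i(\delta,\beta)$ for every simple closed curve $\beta$. If
$\gamma$ is a power of a simple closed curve, then $\delta$ is conjugate to
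$\gamma^{\pm1}$.
\end{stm}

\begin{proof}
We have $t_\gamma^2=t_\delta^2$ in $R$, so the lengths agree on all of $\T$. The
first claim follows from (1.3), which holds for twists along separating curves
too. For the second, pinch the simple curve while all other simple geodesics keep
their lengths bounded below. The length of $\delta$ tends to zero, so by the collar
lemma $\delta$ is a power of the same curve. The lengths fix the exponent up to
sign.
\end{proof}

\begin{stm}{(1.5) Lemma}
Let $a\in\Gamma$ represent a non-separating simple closed curve. There is an
irreducible representation $\varrho_a$ with
$\varrho_a(a)=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ such that:

(i) $D_\gamma(\varrho_a)\neq0$ unless $\gamma$ is conjugate to an element of
$\langle a\rangle$;

(ii) $\varrho_a(v)_{21}\neq0$ for all $v\notin\langle a\rangle$;

(iii) $dt_a\neq0$ at the character of $\varrho_a$.
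\end{stm}

\begin{proof}
By Maskit's construction of boundary groups [Ma], there is a discrete faithful
representation whose only parabolics are the conjugates of the non-trivial powers
of $a$. Lift it to $SL_2(\C)$. As $a$ is non-separating, the lift can be chosen
with $t_a=2$. This gives (i).

If $\varrho_a(v)_{21}=0$, then $[a,v]$ has trace $2$. It is null-homologous, so
(i) forces $[a,v]=1$, that is, $v\in\langle a\rangle$. This gives (ii).

Complete $a$ to standard generators $a,b,\dots$, and let $B$ be the trace-free
part of $\varrho_a(b)$. Replacing $\varrho_a(a)$ by $\varrho_a(a)e^{sB}$ does not
change $[a,b]$, and so deforms the representation. The derivative of $t_a$ at
$s=0$ is $B_{21}$, which is non-zero by (ii).
\end{proof}

\begin{stm}{(1.6) Lemma}
The traces of the non-separating simple closed curves generate $R$, even after
any finite number of these curves is discarded.
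\end{stm}

\begin{proof}
Present $S$ as a $4h$-gon with opposite sides identified. The loops
$x_1,\dots,x_{2h}$ through the center which join midpoints of opposite sides
generate $\Gamma$. The traces of the products of at most three distinct generators
generate $R$ over $\Q$ [GM]. By the identities
$$t_{xy}+t_{xy^{-1}}=t_xt_y,\qquad
t_{xyz}+t_{xzy}=t_xt_{yz}+t_yt_{xz}+t_zt_{xy}-t_xt_yt_z,$$
each such product may be taken in any one order and with any one choice of
exponents $\pm1$.

We can choose it to be simple. For two loops, smooth their crossing. The ends of
three loops lie around the center in the order $1,2,3,1',2',3'$; join $1$ to $2$,
$3$ to $1'$ and $2'$ to $3'$. These curves are non-zero in homology, hence
non-separating. Their images under any mapping class also generate $R$. A high
power of a pseudo-Anosov class moves them off any given finite set.
\end{proof}

Finally we quote the description of the automorphisms of $V$.

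\begin{stm}{(1.7) Theorem} {\rm (March\'e--Simon [MS])}
For every $\C$-algebra automorphism $\theta$ of $\C[V]$ there are
$\phi\in Aut(\Gamma)$ and a homomorphism $\epsilon:\Gamma\to\{\pm1\}$ such that
$\theta(t_\gamma)=\epsilon(\gamma)t_{\phi(\gamma)}$ for all $\gamma$.
\end{stm}

\section{The wave trace by homotopy classes: Proof of Theorem B}

Let $(S,g)\in\A$, with conformal structure $X$. Harmonic functions of an analytic
metric are analytic, so $g$ is analytic in the holomorphic coordinate of $\Hy$.
Let $\Delta\geq0$ be the Laplacian of the lifted metric, and let $E(t,x,y)$ be the
kernel of $\cos t\sqrt\Delta$. It is supported in $d_g(x,y)\leq|t|$. With
$\Gamma_\gamma$ the centralizer of $\gamma$, put
$$w_\gamma(t)=\int_{\Gamma_\gamma\backslash\Hy}E(t,x,\gamma x)\,dA_g(x).$$
The function $d_g(x,\gamma x)$ is proper on $\Gamma_\gamma\backslash\Hy$. So
$w_\gamma$ is a well-defined even distribution, supported in
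$|t|\geq L_g(\gamma)$. The usual unfolding gives a locally finite sum over
conjugacy classes,
$$\sum_j\cos t\sqrt{\lambda_j}=w_1(t)+\sum_{\gamma\neq1}w_\gamma(t),\leqno(2.1)$$
where the $\lambda_j$ are the eigenvalues of $(S,g)$.

\begin{stm}{(2.2) Proposition}
The distribution $w_1$ is real analytic on $t>0$. For $\gamma\neq1$, $w_\gamma$ is
real analytic on $t>L_g(\gamma)$.
\end{stm}

\begin{proof}
We first recall the analytic wave front set of $E$. Let $\tau,\xi,\eta$ be dual to
$t,x,y$. The kernel solves the wave equation both in $(t,x)$ and in $(t,y)$. By the
analytic regularity and propagation theorems [Ho.1], $\WF(E)$ lies in
$\tau^2=|\xi|^2=|\eta|^2\neq0$ and is invariant under both bicharacteristic flows.

Follow a point of $\WF(E)$ to $t=0$ along the first flow. There $x=y$, by finite
propagation speed. Now follow the first flow for a short time and return to $t=0$
along the second. We must again have $x=y$, which forces $\xi=-\eta$. Hence each
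point of $\WF(E)$ comes from a unit speed geodesic $c$ with
$$y=c(0),\quad x=c(t),\quad \eta=\tau\dot c(0),\quad\xi=-\tau\dot c(t).$$

There are no geodesic loops in $\Hy$, so $E$ is analytic near $(t,x,x)$ for
$t\neq0$. This proves the claim for $w_1$.

For $\gamma\neq1$, the quotient $\Gamma_\gamma\backslash\Hy$ is biholomorphic to a
plane annulus, in which the integrand is compactly supported for bounded $t$. We
apply the rules for $\WF$ under pull-back and integration [Ho.2, \S8.5]. The
pull-back to $y=\gamma x$ is allowed because $\tau\neq0$. It follows that
$w_\gamma$ is analytic near $t$, unless some geodesic as above has
$c(0)=\gamma c(t)$ and $\xi+\gamma^*\eta=0$. The latter condition reads
$\dot c(0)=\gamma_*\dot c(t)$. Then $c$ projects to a closed geodesic of length
$|t|$ in the class $\gamma^{\pm1}$, so $|t|=L_g(\gamma)$.
\end{proof}

\noindent{\bf Proof of Theorem B:} Let $g$ and $g'$ be isospectral. Put
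$u_0=w_1$, and $u_r=\sum_{L_g(\gamma)=r}w_\gamma$ for $r>0$. Define $u_r'$
likewise. Let $0=r_0<r_1<\cdots$ consist of $0$ and the lengths of closed geodesics
of either metric. Suppose that $u_{r_i}=u'_{r_i}$ for $i<j$. By (2.1),
$u_{r_j}=u'_{r_j}$ on $|t|<r_{j+1}$. Both are even and analytic on $t>r_j$, so they
agree on $\R$. By induction, $u_r=u'_r$ for all $r$.

Let $p(s,x,y)$ be the heat kernel of $\Delta$, and put
$$Z_\gamma(s)=\int_{\Gamma_\gamma\backslash\Hy}p(s,x,\gamma x)\,dA_g(x).$$
We have $e^{-s\Delta}=\int G_s(t)\cos t\sqrt\Delta\,dt$, where
$G_s(t)=(4\pi s)^{-1/2}e^{-t^2/4s}$. Take an even partition of unity $\chi_j$,
$j\geq0$, with $\chi_j$ supported in $j-1\leq|t|\leq j+1$ and with derivatives
bounded uniformly in $j$. Fix $s$. The kernel of
$\int\chi_jG_s\cos t\sqrt\Delta\,dt$ vanishes for $d_g(x,y)>j+1$. It is uniformly
$O(e^{-j^2/5s})$, by the spectral theorem and elliptic regularity. The part of
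$\Gamma_\gamma\backslash\Hy$ where $d_g(x,\gamma x)\leq j+1$ has area $O(e^{Cj})$.
Therefore
$$Z_\gamma(s)=\sum_j\langle w_\gamma,\chi_jG_s\rangle,$$
and $\sum_{L_g(\gamma)=r}Z_\gamma(s)$ is a spectral invariant.

By definition, $\int_0^\infty Z_\gamma(s)\,ds/s$ is the mass which the Brownian
loop measure of $(S,g)$ gives to the class $\gamma$. By [WX, Lemma 1.1], for every
metric $g$ in the conformal class $X$ and every $\gamma\neq1$,
$$\int_0^\infty Z_\gamma(s)\,\frac{ds}{s}
=\frac1{m(\gamma)}\,\frac{1}{e^{\ell_X(\gamma)}-1}.$$
Summing over $L_g(\gamma)=r$ gives (0.1).\qed

\section{Square classes: Proof of Theorem II}

In this section $t_\gamma,D_\gamma$ denote values at a lift of $X$, and
$t'_\gamma,D'_\gamma$ values at a lift of $X'$. We have
$$\frac{2}{e^{\ell_X(\gamma)}-1}=\coth\tfrac12\ell_X(\gamma)-1,\qquad
\coth\tfrac12\ell_X(\gamma)=\frac{|t_\gamma|}{\sqrt{D_\gamma}}.\leqno(3.1)$$
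For a field $F\subset\R$, write $D\sim\tilde D$ if $D/\tilde D$ is a square in $F$.
Square roots of pairwise inequivalent positive elements of $F$ are linearly
independent over $F$. Thus Theorem B and (3.1) give at once:

\begin{stm}{(3.2) Lemma}
Let $g,g'$ be isospectral metrics in $\A$, with conformal structures $X,X'$. Let
$F\subset\R$ contain $K_X$ and $K_{X'}$, and let $D>0$ be a non-square in $F$. Then
for all $r$,
$$\sum_{L_g(\gamma)=r,\ D_\gamma\sim D}\frac{\coth\frac12\ell_X(\gamma)}{m(\gamma)}
=\sum_{L_{g'}(\delta)=r,\ D'_\delta\sim D}
\frac{\coth\frac12\ell_{X'}(\delta)}{m(\delta)}.$$
\end{stm}

The next lemma does not depend on how the terms in (0.1) are grouped.

\begin{stm}{(3.3) Lemma}
Partition the non-trivial conjugacy classes of $\Gamma$ into finite sets. Let
$X\in\T$, and suppose that the sum of $m(\gamma)^{-1}(e^{\ell_X(\gamma)}-1)^{-1}$
over each set lies in a field $k\subset\R$. Then every element of $K_X$ is
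algebraic over $k$.
\end{stm}

\begin{proof}
Put $F=kK_X$. If some $D_\gamma$ were not a square in $F$, the sum containing
$\gamma$ would have a strictly positive component in $F\sqrt{D_\gamma}$, by (3.1).
It could not then lie in $F$. So every $D_\gamma$ is a square in $F$.

Suppose that $t_a$ is transcendental over $k$ for some $a\in\Gamma$. Extend $t_a$
to a transcendence basis of $F/k$. Let $k_1\subset\C$ be the algebraic closure of
the field generated over $k$ by the other members of the basis. Then $k_1F$ is a
function field in one variable over $k_1$, in which an eigenvalue $\lambda$ of $a$
is non-constant.

Choose $b$ not commuting with $a$. In an eigenbasis of $a$, all entries of $b$ are
non-zero. Its diagonal entries $P,Q$ therefore satisfy $PQ\neq0,1$. They lie in
$F$, since $t_{a^nb}=P\lambda^n+Q\lambda^{-n}$. We have
$$\lambda^{2n}D_{a^nb}=(P\lambda^{2n}+Q)^2-4\lambda^{2n}
=P^2(\lambda^{2n}-\rho_1)(\lambda^{2n}-\rho_2).$$
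The roots $\rho_1,\rho_2$ are non-zero and independent of $n$. They are distinct,
since the discriminant is $16(1-PQ)$.

Let $Y$ be the smooth projective curve with function field $k_1F(\rho_1,\rho_2)$,
and let $h_Y$ be its genus. Let $\Sigma\subset Y$ be the finite set of zeros and
poles of $\lambda,\rho_1,\rho_2$ and $\rho_1-\rho_2$. Put
$f_n=\lambda^{2n}/\rho_1$, so that $\deg f_n\to\infty$. Since $D_{a^nb}$ is a
square, every zero of $f_n-1$ outside $\Sigma$ has even order.

We count zeros as in the Mason--Stothers theorem. The form $df_n/f_n$ has only
simple poles, all in $\Sigma$, so it has at most $2h_Y-2+|\Sigma|$ zeros. A zero of
$f_n-1$ of order $e$ is a zero of this form of order $e-1$, and $e\leq2(e-1)$ if
$e\geq2$. Hence
$$\deg f_n\leq|\Sigma|+2(2h_Y-2+|\Sigma|)$$
for all large $n$, a contradiction.
\end{proof}

\noindent{\bf Proof of Theorem II:} Let $k=\Q(W(r):r>0)$. It is a countable field
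determined by the spectrum. By (3.1) and Lemma 3.3, $k$ and $K_X$ have the same
algebraic closure. This is the second assertion.

Suppose that $g_j$ is an infinite isospectral sequence in $\A$ whose conformal
structures $X_j$ are pairwise inequivalent. By [OPS], isospectral sets of closed
surfaces are compact in the $C^\infty$ topology modulo diffeomorphisms. So we may
assume that $g_j$ converges on $S$ to a smooth metric $g_\infty$, and that
$X_j\to X_\infty$ in $\T$.

The ratios $L_{g_j}(\gamma)/L_{g_\infty}(\gamma)$ tend to $1$ uniformly in
$\gamma$. All $L_{g_j}(\gamma)$ belong to the fixed closed discrete set
$\{r:W(r)>0\}$. Consequently, for each $r$, the set $\{\gamma:L_{g_j}(\gamma)=r\}$
coincides for large $j$ with the finite set
$C_r=\{\gamma:L_{g_\infty}(\gamma)=r\}$. Thus each of the real analytic functions
$$\Phi_r(Y)=\sum_{\gamma\in C_r}\frac1{m(\gamma)}\,
\frac1{e^{\ell_Y(\gamma)}-1}-W(r),\qquad Y\in\T,$$
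vanishes at $X_j$ for all large $j$.

The ring of analytic germs at $X_\infty$ is Noetherian, so finitely many $\Phi_r$
generate the ideal generated by all of them. The point $X_\infty$ is not isolated
in the common zero set of these finitely many functions. By the curve selection
lemma, that set contains a non-constant analytic arc through $X_\infty$. Every
$\Phi_r$ vanishes on the arc near $X_\infty$, and hence on the whole arc. By Lemma
3.3, all traces at all points of the arc are algebraic over $k$. But a point of
$\T$ is determined by finitely many lengths, so only countably many points have
this property. This is a contradiction.\qed

\section{Recovery of the conformal structure}

\begin{stm}{(4.1) Proposition}
Let $g,g'$ be isospectral metrics in $\A$, with conformal structures $X,X'$. If $X$
is transcendental, then the hyperbolic surfaces $X$ and $X'$ are isometric.
\end{stm}

\begin{proof}
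By Theorem II, $X'$ is transcendental too, and $F=K_XK_{X'}$ is a finite extension
of $K_X$. We identify $K_X$ with $K$ by evaluation. The relation $\sim$ will refer
to $F$. Since $F/K$ has finitely many quadratic subextensions, the elements of
$K^*$ which become squares in $F$ form finitely many classes modulo $K^{*2}$. Let
$e_1,\dots,e_q$ represent them.

Let $\alpha$ be a non-separating simple closed curve. By Lemma 1.5 (iii), the zero
set of $D_\alpha$ has a unique irreducible component $H_\alpha$ through the
character of $\varrho_\alpha$, and $\ord_{H_\alpha}D_\alpha=1$. By Lemma 1.5 (i),
$\ord_{H_\alpha}D_\gamma=0$ unless $\gamma$ is conjugate to a power of $\alpha$. In
particular, distinct unoriented curves give distinct divisors. So all but finitely
many $\alpha$ satisfy
$$\ord_{H_\alpha}e_i=0\quad(1\leq i\leq q),\qquad
\coth\tfrac12\ell_X(\alpha)<2.\leqno(4.2)$$

Fix such an $\alpha$. An element of $K^*$ which is a square in $F$ has even order
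along $H_\alpha$. Hence $D_\alpha$ is not a square in $F$, and
$D_\gamma\sim D_\alpha$ holds exactly for the classes $\alpha^{\pm j}$, $j\geq1$.
Apply Lemma 3.2 with $D=D_\alpha$. Its left side equals
$$\frac2j\coth\tfrac j2\ell_X(\alpha)<\frac4j\qquad\mbox{if } r=jL_g(\alpha),$$
and vanishes for all other $r$.

So there are classes $\delta$ with $D'_\delta\sim D_\alpha$. Their primitive roots
have the same property. A primitive pair $\delta^{\pm1}$ contributes more than $2$
to the right side at $r=L_{g'}(\delta)$, and all contributions are positive. It
follows that every such pair has $L_{g'}(\delta)=L_g(\alpha)$, and that there is
only one such pair. Its proper powers are longer. The identity at $r=L_g(\alpha)$
therefore reduces to $\ell_{X'}(\delta)=\ell_X(\alpha)$.

Thus the trace at $X$ of every $\alpha$ satisfying (4.2) lies in $R_{X'}$. By Lemma
1.6, $R_X\subset R_{X'}$, and by symmetry $R_X=R_{X'}$. The evaluations at lifts of
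$X$ and $X'$ are then two isomorphisms of $R$ onto the same ring. They differ by an
automorphism of $R$, which extends to $\C[V]=R\otimes\C$. Theorem 1.7 gives
$\phi\in Aut(\Gamma)$ with $\ell_X(\gamma)=\ell_{X'}(\phi(\gamma))$ for all
$\gamma$. Hyperbolic surfaces with the same marked lengths are isometric.
\end{proof}

\section{Curves of equal hyperbolic length}

By Proposition 4.1, in proving Theorem I we may assume that $g$ and $g'$ lie in one
transcendental conformal class $X$ on $S$. From now on we write
$\ell=\ell_X$, $L=L_g$ and $L'=L_{g'}$.

\begin{stm}{(5.1) Lemma}
Let $\gamma,\delta\neq1$. Then $D_\gamma$ is not a square in $K$. If
$D_\gamma D_\delta$ is a square in $K$, then $\ell(\delta)/\ell(\gamma)$ is
rational.
\end{stm}

\begin{proof}
Choose a non-separating simple $\beta$ with $i(\gamma,\beta)>0$. Consider the twist
family $\varrho_z$ along $\beta$ which passes through $X$ at $z=1$. A non-zero
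element of $R$ does not vanish at $z=1$, so restriction to the family embeds $K$ in
$\C(z)$.

For $z>0$ let $\lambda_\gamma(z)$ be the eigenvalue of $\varrho_z(\gamma)$ of
modulus greater than $1$. It is a branch of an algebraic function. This function
has no zeros or poles over $\C^*$, because $\lambda_\gamma+\lambda_\gamma^{-1}$ is
a Laurent polynomial. If it were rational, it would be a monomial. But by (1.3) its
modulus tends to infinity both as $z\to0$ and as $z\to\infty$. So $D_\gamma$ is not
a square in $\C(z)$, and hence not in $K$.

If $D_\gamma D_\delta$ is a square, then $\lambda_\gamma$ and $\lambda_\delta$
generate the same quadratic extension of $\C(z)$. Its involution inverts both of
them, and so it inverts
$$f=\lambda_\gamma^{\,i(\delta,\beta)}\,\lambda_\delta^{-i(\gamma,\beta)}.$$
By (1.3), $f$ and $1/f$ are bounded on $(0,\infty)$. So neither branch of $f$ has a
pole over $0$ or $\infty$. There are no poles over $\C^*$ either. Hence $f$ is
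constant, and $f=1/f$. At $z=1$ this says
$i(\delta,\beta)\ell(\gamma)=i(\gamma,\beta)\ell(\delta)$.
\end{proof}

\begin{stm}{(5.2) Proposition}
For every $\gamma\neq1$ there is $\delta\in\Gamma$ with $\ell(\delta)=\ell(\gamma)$
and $L'(\delta)=L(\gamma)$.
\end{stm}

\begin{proof}
Apply Lemma 3.2 with $F=K_X$, $D=D_\gamma$ and $r=L(\gamma)$. By Lemma 5.1, the
finitely many hyperbolic lengths which occur are positive integer multiples
$j\ell_*$ of one number $\ell_*$. The function $t_\gamma$ is non-constant on $V$,
so its value at $X$ is transcendental, and so is $u=e^{\ell_*}$. Hence the numbers
$$\coth\tfrac12j\ell_*=\frac{u^j+1}{u^j-1},\qquad j\geq1,$$
are linearly independent over $\Q$. Indeed, in a relation between these rational
functions of $u$, the one with largest $j$ would be the only one with a pole at
$e^{2\pi i/j}$. The term of length $\ell(\gamma)$ has a positive coefficient on the
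left side of Lemma 3.2, so it occurs on the right side.
\end{proof}

Fix simple closed geodesics $\alpha,\beta$ of $X$ which meet exactly once. Let
$a,b\in\Gamma$ be the corresponding loops, based at the intersection point. Let
$\tilde\alpha\subset\Hy$ be the axis of $a$. For $w\in\Gamma$ and $n\in\Z^3$ put
$$\gamma(n)=a^{n_1}w_1\,a^{n_2}w_2\,a^{n_3}w_3,\qquad (w_1,w_2,w_3)=(b,b,w).$$
Indices are read modulo $3$.

\begin{stm}{(5.3) Proposition}
There is a finite set $\N\subset PGL_2(\R)$ with the following property. For each
$w\notin\langle a\rangle$ there are triples $n$, with $\min n_i$ arbitrarily large,
such that every $\delta$ with $\ell(\delta)=\ell(\gamma(n))$ is, up to inversion
and conjugation in $\Gamma$, of the form
$$a^{\epsilon_1n_1}v_1\,a^{\epsilon_2n_2}v_2\,a^{\epsilon_3n_3}v_3,\qquad
\epsilon_i=\pm1,\quad v_i=N_iw_iN_{i+1}^{-1}\in\Gamma,\quad N_i\in\N.\leqno(5.4)$$
\end{stm}

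\begin{proof}
We choose the lift of $X$ to $SL_2(\R)$, and a basis, so that
$a=\mathrm{diag}(\lambda,\lambda^{-1})$ with $\lambda>1$. Every
$v\notin\langle a\rangle$ then has four non-zero entries.

\smallskip
{\it Step 1: finitely many shapes.} We claim that for fixed $w$ there is a finite
list of tuples $(v_1,\dots,v_p)$ in $\Gamma$, independent of $n$, such that every
$\delta$ with $\ell(\delta)=\ell(\gamma(n))>0$ is conjugate to some
$$a^{k_1}v_1\cdots a^{k_p}v_p,\qquad k\in\Z^p.\leqno(5.5)$$
Since $h\geq2$, there are finitely many simple closed geodesics, disjoint from
$\alpha$, which together with $\alpha$ cut $S$ into discs and two annuli adjacent
to $\alpha$. Let $\mathcal B$ consist of these geodesics and $\alpha$. The
intersection numbers of $\gamma(n)$ with the members of $\mathcal B$ are bounded
independently of $n$. By Lemma 1.4, so are those of $\delta$.

If $\delta$ is a power of a member of $\mathcal B$, it is conjugate to
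$\gamma(n)^{\pm1}$ by the same lemma. Otherwise $\mathcal B$ cuts its geodesic into
a bounded number of arcs. The arcs in the discs have bounded length. Each arc in an
annulus is homotopic, with fixed endpoints, to a power of $\alpha$ preceded and
followed by paths of bounded length. The claim follows.

\smallskip
{\it Step 2: an affine family.} For each tuple in the list and each sign, consider
the equation
$$\tr\gamma(n)=\pm\tr(a^{k_1}v_1\cdots a^{k_p}v_p),\qquad (n,k)\in\Z^{3+p}.
\leqno(5.6)$$
It has the form $\sum c_\nu\lambda^{l_\nu(n,k)}=0$, with fixed $c_\nu\neq0$ and
integral linear forms $l_\nu$. Its solution set is a finite union of cosets of
subgroups. This is an elementary case of Laurent's theorem [L], and we recall the
argument. At a solution, split the sum into minimal vanishing subsums. In such a
subsum the differences of the exponents are bounded. Otherwise, along a sequence,
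we could divide by the largest power and pass to a limit, and find that a proper
subsum vanishes. Fixing the splitting and the differences defines a coset of
solutions, and there are finitely many choices.

The cosets whose projections to $\Z^3$ have rank less than three project into
finitely many affine planes. Choose any $n^0$ with large coordinates off these
planes. Let $\ell(\delta)=\ell(\gamma(n^0))$, and write $\delta$ in the form (5.5)
with exponent $k^0$. Then $(n^0,k^0)$ lies in a coset which projects onto
$n^0+\Lambda$, where $\Lambda\subset\Z^3$ has finite index. As $\Lambda$ is free,
there is an affine map $k:n^0+\Lambda\to\Z^p$ with $k(n^0)=k^0$ along which (5.6)
holds. Let $\delta(n)$ be the corresponding word (5.5). Since $X$ is
transcendental,
$$t_{\gamma(n)}=\pm t_{\delta(n)}\quad\mbox{on all of }V,\qquad n\in n^0+\Lambda,
\leqno(5.7)$$
with a fixed sign.

\smallskip
{\it Step 3: there are three blocks.} We simplify the cyclic word $\delta(n)$. We
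absorb any constant power $a^{k_j}$ into the adjacent letters, and we merge two
powers of $a$ separated by some $v_j\in\langle a\rangle$. At the end, there are two
possibilities. Either $\delta(n)$ is a constant word or a power of $a$, or else all
$k_j$ are non-constant and all $v_j\notin\langle a\rangle$.

Evaluate (5.7) at the representation $\varrho_a$ of Lemma 1.5. Both sides are
polynomials in $n$. By Lemma 1.5 (ii), the top degree part on the left is a
non-zero multiple of $n_1n_2n_3$. This excludes the first possibility. In the
second, the top degree part on the right is $\pm\prod_j\varrho_a(v_j)_{21}$ times
the product of the linear parts of the $k_j$. So $p=3$, and these linear parts are
non-zero multiples of $n_1,n_2,n_3$ in some order. After a cyclic permutation and
possibly an inversion, $k_j=\epsilon_jn_j+d_j$ with $\epsilon_j\neq0$.

\smallskip
{\it Step 4: comparison of coefficients.} Now evaluate (5.7) at $X$. Index rows and
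columns by $\pm1$, so that
$$\tr\gamma(n)=\sum_{s\in\{\pm1\}^3}\lambda^{s_1n_1+s_2n_2+s_3n_3}
\prod_iw_i(s_i,s_{i+1}).$$
There is a similar formula for $\delta(n)$, and all coefficients in both are
non-zero. Distinct characters of $\Lambda$ are linearly independent, so
$\epsilon_j=\pm1$. The $d_j$ are then integers, and we absorb $a^{d_j}$ into $v_j$.

Put $J_i=I$ if $\epsilon_i=1$, and
$J_i=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ if
$\epsilon_i=-1$. Then $a^{\epsilon_i}=J_iaJ_i^{-1}$. With
$\tilde v_i=J_i^{-1}v_iJ_{i+1}$ we get
$\tr\delta(n)=\tr\prod_ia^{n_i}\tilde v_i$. So the entrywise quotients
$q_i(s,s')=\tilde v_i(s,s')/w_i(s,s')$ satisfy
$$q_1(s_1,s_2)\,q_2(s_2,s_3)\,q_3(s_3,s_1)=\mbox{const}.$$
Fixing one variable shows that each $q_i(s,s')$ is a product $f_i(s)f^*_i(s')$.
Varying one variable then shows that $f_i^*f_{i+1}$ is constant. Put
$N_i=J_i\,\mathrm{diag}(f_i(1),f_i(-1))$. These elements of $PGL_2(\R)$ preserve
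$\tilde\alpha$, and $v_i=N_iw_iN_{i+1}^{-1}$ in $PGL_2(\R)$.

\smallskip
{\it Step 5: the set $\N$.} Since $w_1=w_2=b$, the three lines
$$N_1b\tilde\alpha=v_1\tilde\alpha,\qquad N_2b\tilde\alpha=v_2\tilde\alpha,\qquad
N_3b^{-1}\tilde\alpha=v_2^{-1}\tilde\alpha$$
are lifts of $\alpha$. Consider all isometries $N$ which preserve $\tilde\alpha$
and carry one of the lines $b^{\pm1}\tilde\alpha$ to a lift of $\alpha$. This set
does not depend on $w$. Since $\alpha$ is simple, the line in question has a common
perpendicular with $\tilde\alpha$. After multiplying $N$ on the left by a power of
$a$, we may assume that it moves the foot of this perpendicular by at most
$\ell(a)$. The image line is then one of finitely many lifts. The images of two
ultraparallel lines determine an isometry up to finitely many choices. Hence our
set is $\langle a\rangle\N$ with $\N$ finite.

Replacing $N_i$ by $a^{-j_i}N_i$ replaces $v_i$ by $a^{-j_i}v_ia^{j_{i+1}}$, which
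does not change the conjugacy class of $\delta(n)$. So we may take $N_i\in\N$.
Setting $n=n^0$ finishes the proof.
\end{proof}

\section{Marking the lengths: Proofs of Theorem I and Corollary I.1}

For $N\in PGL_2(\R)$ put $H_N=\Gamma\cap N^{-1}\Gamma N$. Let $\hat\Gamma$ be the
set of $N$ for which $H_N$ has finite index in $\Gamma$. By equality of covolumes,
this is the commensurator of $\Gamma$, and so it is a group.

\begin{stm}{(6.1) Lemma}
The index of $\Gamma$ in $\hat\Gamma$ is at most two. In particular $\hat\Gamma$
normalizes $\Gamma$.
\end{stm}

\begin{proof}
Let $N\in\hat\Gamma$, and let $y$ be conjugate in $\Gamma$ to $a$ or $b$. Some
$Ny^mN^{-1}$, $m\geq1$, lies in $\Gamma$. By Lemma 1.4 it is conjugate in $\Gamma$
to $y^{\pm m}$. So $N$ takes lifts of $\alpha$ to lifts of $\alpha$, and lifts of
$\beta$ to lifts of $\beta$. Since $\alpha$ and $\beta$ meet once, we can multiply
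$N$ by an element of $\Gamma$ so that it fixes a given lift of their intersection
point and preserves both lines through it. These lines are not perpendicular.
Otherwise the distinct simple curves $ab$ and $ab^{-1}$ would have equal length,
contrary to Lemma 1.4. So $N$ is the identity or the half-turn about that point.
\end{proof}

\begin{stm}{(6.2) Proposition}
There is $N\in\hat\Gamma$ such that $L(u)=L'(NuN^{-1})$ for all $u\in\Gamma$.
\end{stm}

\begin{proof}
Put $f_N(u)=L(u)-L'(NuN^{-1})$. There are at most two such functions, and
$f_N(u^k)=|k|f_N(u)$. By Lemma 1.4 and Proposition 5.2, $L'(a)=L(a)$ and
$f_N(a)=0$.

Suppose that no $f_N$ vanishes identically. Then there is one $u$ with
$f_N(u)\neq0$ for all $N\in\hat\Gamma$. Indeed, the only case to consider is that
of two functions $f,\tilde f$ and two elements with
$$f(u_1)\neq0=\tilde f(u_1),\qquad \tilde f(u_2)\neq0=f(u_2).$$
Such $u_1,u_2$ are not powers of one element. By Lemma 1.2 (ii),
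$u=u_1^ku_2^k$ will do for large $k$. Fix such a $u$. It is not conjugate to a
power of $a$, so no conjugate of $u$ shares a fixed point with $a$.

We next arrange to avoid the elements of $\N$ outside $\hat\Gamma$. By
B.~H.~Neumann's lemma, a group is not a finite union of cosets of subgroups of
infinite index. So there is a finite set $\mathcal E\subset\Gamma$ with more than
$|\N|^2$ elements such that $e'e^{-1}\notin H_N$ for all distinct
$e,e'\in\mathcal E$ and all $N\in\N\setminus\hat\Gamma$. Given $k$, such an $N$,
and $N'\in\N$, at most one $e\in\mathcal E$ satisfies $Neu^kN'^{-1}\in\Gamma$.
Hence for each $k$ we can choose $e\in\mathcal E$ so that $w=eu^k$ satisfies
$$N,N'\in\N,\quad NwN'^{-1}\in\Gamma\quad\Longrightarrow\quad N\in\hat\Gamma.
\leqno(6.3)$$
For large $k$ we have $w\notin\langle a\rangle$, because $eu^+\neq a^\pm$.

Choose a large triple $n$ as in Proposition 5.3 for this $w$. In what follows the
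bounds are independent of $k$ and $n$. By Lemma 1.2 (ii), the factorization
$\gamma(n)=a^{n_1}\cdot b\cdot a^{n_2}\cdot b\cdot a^{n_3}\cdot w$ is $O(1)$-tight,
and
$$L(\gamma(n))=(n_1+n_2+n_3)L(a)+kL(u)+O(1).\leqno(6.4)$$

By Proposition 5.2 there is $\delta$ with $\ell(\delta)=\ell(\gamma(n))$ and
$L'(\delta)=L(\gamma(n))$. We may take $\delta$ in the form (5.4). Since $\N$ is
finite, $|v_i|_X=|w_i|_X+O(1)$. So the factorization (5.4) is $O(1)$-tight too, and
Lemma 1.2 (i) gives
$$L'(\delta)=(n_1+n_2+n_3)L'(a)+|v_3|_{g'}+O(1).\leqno(6.5)$$
By (6.3), $N_3\in\hat\Gamma$. In the product
$$v_3=(N_3eN_3^{-1})\,(N_3uN_3^{-1})^k\,(N_3N_1^{-1})$$
all three factors therefore lie in $\Gamma$, and the outer two range over finite
sets. Hence $|v_3|_{g'}=kL'(N_3uN_3^{-1})+O(1)$. Comparing (6.4) and (6.5), we get
$kf_{N_3}(u)=O(1)$. For large $k$ this contradicts the choice of $u$.
\end{proof}

\noindent{\bf Proof of Theorem I:} The element $N$ of Proposition 6.2 normalizes
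$\Gamma$, so it induces an isometry of $X$. Pulling $g'$ back by it, we may assume
that $L'=L$ and that $g'=\varphi^2g$ with $\varphi>0$. We finish with Katok's
argument for conformal metrics [Ka].

Choose four elements of $\Gamma$ whose matrices span $M_2(\R)$. For every $\gamma$,
one of them, $s$, satisfies $|\tr(\gamma s)|\geq c\|\gamma\|$, with $c>0$ fixed.
Since $|\gamma|_X=2\log\|\gamma\|+O(1)$, the factorization $\gamma\cdot s$ is
$O(1)$-tight for all but finitely many $\gamma$. By Lemma 1.2 (i),
$$|\gamma|_g=L(\gamma s)+O(1)=L'(\gamma s)+O(1)=|\gamma|_{g'}+O(1).$$
As $S$ is compact, $|d_g-d_{g'}|\leq C$ on $\Hy\times\Hy$.

Every unit speed $g$-geodesic $c$ is minimizing in $\Hy$. Therefore
$$\int_0^T\varphi(c(t))\,dt\geq d_{g'}(c(0),c(T))\geq T-C.$$
Average over the initial vector with respect to Liouville measure, divide by $T$,
and let $T\to\infty$. The mean of $\varphi$ over $(S,g)$ is thus at least $1$. The
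mean of $\varphi^2$ equals $1$, since the two areas agree. So the mean of
$(\varphi-1)^2$ is at most $0$, and $g'=g$.\qed

\medskip
\noindent{\bf Proof of Corollary I.1:} Almost every $X$ is transcendental, by
\S1.2. The conformal metric of curvature $\kappa$ is analytic and has no conjugate
points, so Theorem I applies.\qed

\end{document}
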